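\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\covol}{covol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

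\begin{document}

\title{Locating the projective deformations\\ of hyperbolic Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the long Dehn fillings of a cusped hyperbolic 3--manifold that deform projectively to first order are exactly the solutions of a finite system of polynomial equations in the filling coefficients. If there is one cusp, then either all but finitely many fillings deform to first order, or all but finitely many are rigid. The second alternative holds for every hyperbolic two-bridge knot and once-punctured torus bundle. We also show that generic highly twisted Heegaard splittings of every genus at least three are projectively rigid. The proofs use heights, unlikely intersections in algebraic tori and the geometry of character varieties.
\end{abstract}

\section{Introduction}

By Mostow rigidity, a closed 3--manifold has at most one hyperbolic structure. Through the Klein model this is also a \emph{strictly convex projective structure}, and as such it can sometimes be deformed, for instance by bending along a totally geodesic surface \cite{JM}. Cooper, Long and Thistlethwaite \cite{CLT1,CLT2} examined 4500 census manifolds. Only 61 of them deform to first order, and there are genuine deformations that do not come from bending. Haraway and Tillmann \cite{HT} end their study of the moduli space of the once-punctured torus by asking what separates the 3--manifolds that deform from those that do not.

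The closed hyperbolic 3--manifolds of bounded volume are Dehn fillings of finitely many cusped manifolds, so it is natural to ask this question for fillings. Heusener and Porti \cite{HP} proved that if a one-cusped manifold is infinitesimally projectively rigid relative to its boundary, then infinitely many of its fillings are rigid. Daly \cite{Daly} verified rigidity by computer for many fillings of the figure-eight knot. For conformal deformations of fillings of two-bridge knots, Kapovich \cite{Kap} obtained infinitely many rigid fillings, and Francaviglia and Porti \cite{FP} all but finitely many. On the side of existence, see \cite{BDL} for deformations of cusped manifolds and \cite{Mon} for a generalisation of bending.

There are two obstacles to going further. First, local methods only confine the exceptional fillings to a real analytic subset of Dehn surgery space, and such a set can contain infinitely many lattice points. To our knowledge, finiteness of the exceptions was open even for the figure-eight knot. Second, the hypothesis on the cusped manifold has to be checked case by case, since the relevant coefficient module lies just outside the range of the classical vanishing theorems.

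The main result of this paper is that, for every cusped hyperbolic 3--manifold, first-order flexibility of the long fillings is decided by finitely many polynomial equations in the filling coefficients. Thus it behaves like the first Betti number, which is decided by a linking matrix. This is Theorem~\ref{thm:main} in \S\ref{sec:fillings}. It gives a zero--one law for manifolds with one cusp, and a finite description of the infinitesimally flexible manifolds below any volume bound. It follows from a statement about arbitrary real algebraic conditions on the holonomy (Theorem~\ref{thm:general}).

We then address the second obstacle by moving the holonomy and its complex conjugate independently. This shows that all but finitely many fillings are rigid for every hyperbolic two-bridge knot and once-punctured torus bundle (Theorem~\ref{thm:examples}). It also shows that a generic highly twisted Heegaard splitting is rigid (Theorem~\ref{thm:heegaard}), which is a precise form of the rarity observed in \cite{CLT1}.

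The use of unlikely intersections to study Dehn filling is due to Jeon \cite{Jeon1,Jeon2}. He showed that filling holonomies have bounded height, and he used cusp shapes to restrict multiplicative relations among them. Our Diophantine tools in \S\ref{sec:heights} follow Habegger \cite{Hab}, Bombieri, Masser and Zannier \cite{BMZ}, and Habegger and Pila \cite{HaP}. What is new is the exact description of the solution sets for conditions that involve both complex conjugation and the slopes themselves, together with the vanishing results of \S\ref{sec:rigidity} and \S\ref{sec:heegaard}.

\section{Dehn fillings}
\label{sec:fillings}

All manifolds are connected and orientable. For a closed hyperbolic 3--manifold $N$, let
\[
f(N)=\dim H^1(\pi_1N;\mathfrak{sl}_4\R),
\]
where $\pi_1N$ acts through its holonomy in $\mathrm{SO}(3,1)$. This is the dimension of the space of infinitesimal deformations of the projective structure. We call $N$ \emph{infinitesimally flexible} if $f(N)>0$, and \emph{rigid} if $f(N)=0$. If $N$ is rigid, then its hyperbolic structure is an isolated point of the moduli space of convex projective structures \cite{Weil}.

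Let $M$ be a complete hyperbolic 3--manifold of finite volume with $k\ge1$ cusps, and let $\Gamma=\pi_1M$. Choose a basis $m_i,l_i$ of each peripheral subgroup $P_i\cong\Z^2$. A \emph{filling coefficient} is a tuple $\gamma=(\gamma_1,\dots,\gamma_k)$ of primitive vectors $\gamma_i=p_im_i+q_il_i$. We write $M(\gamma)$ for the filled manifold and $[\gamma]\in(\PP^1)^k$ for the tuple of slopes. The coefficient is \emph{$L$--long} if $|p_i|+|q_i|>L$ for every $i$.

A \emph{family} is the set of filling coefficients satisfying finitely many equations, each of one of the following types:
\begin{enumerate}
\item[(i)] $\gamma_j=A\gamma_i$, where $i\ne j$ and $A\colon P_i\otimes\Q\to P_j\otimes\Q$ is a similarity of the Euclidean structures on the two cusps, possibly reversing orientation;
\item[(ii)] $c(\gamma)=0$, where $c$ is a non-zero rational polynomial that is homogeneous in each pair $(p_i,q_i)$.
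\end{enumerate}
A family is \emph{proper} if there is at least one equation. In that case its slopes lie on a hypersurface of $(\PP^1)^k$.

To see why type (i) is natural, take a cusped manifold with a closed totally geodesic boundary component and double it along that component. If mirror-image cusps are filled along long mirror-image slopes, then the reflection survives, and one can bend along its fixed surface.

\begin{theorem}\label{thm:main}
For every $M$ there are integers $d(M)\ge0$ and $L$ with the following properties. Every $L$--long filling $M(\gamma)$ is hyperbolic and satisfies $f(M(\gamma))\ge d(M)$. For each $r>d(M)$ there are finitely many proper families such that an $L$--long coefficient $\gamma$ satisfies $f(M(\gamma))\ge r$ if and only if it lies in one of them.
\end{theorem}

If $k=1$, then a proper family is finite. This gives:

\begin{corollary}\label{cor:one}
If $M$ has one cusp, then $f(M(\gamma))=d(M)$ for all but finitely many $\gamma$.
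\end{corollary}

\begin{corollary}\label{cor:volume}
For each $v>0$ there are finitely many families of fillings of cusped manifolds, all of whose members are infinitesimally flexible apart from those that are not long, such that their long members include all but finitely many of the infinitesimally flexible closed hyperbolic 3--manifolds of volume at most $v$.
\end{corollary}

Here ``long'' means $L$--long for the constant that Theorem~\ref{thm:main} assigns to the cusped manifold in question.

\begin{proof}
By the J{\o}rgensen--Thurston theorem \cite[Ch.~5]{Th}, \cite[Ch.~E]{BP}, the hyperbolic 3--manifolds of volume at most $v$ form a compact set in the geometric topology. Closed manifolds are isolated in it, and for any $L$ a cusped manifold has a neighbourhood whose closed members are $L$--long fillings. Choose a finite cover by such neighbourhoods and apply Theorem~\ref{thm:main}.
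\end{proof}

In \S\ref{sec:holonomy} we state the general theorem, and in \S\ref{sec:cohomology} we deduce Theorem~\ref{thm:main} from it. The general theorem is proved in \S\ref{sec:heights} and \S\ref{sec:families}. The number $d(M)$ is studied in \S\ref{sec:rigidity} and \S\ref{sec:heegaard}.

\section{Holonomy}
\label{sec:holonomy}

We recall Thurston's Dehn filling theorem in the form given in \cite{Th,NZ}. Lift the holonomy of $M$ to $\rho_0\colon\Gamma\to\SL_2\C$. It lies on a unique irreducible component $\Rep_0$ of $\Hom(\Gamma,\SL_2\C)$. This component has dimension $k+3$, and its set of characters is the \emph{canonical component} $X_0$.

There is a holomorphic family $\rho_u$, for $u$ near $0\in\C^k$, whose characters $\chi_u$ fill a neighbourhood of $\chi_0$. The elements $\rho_u(m_i)$ and $\rho_u(l_i)$ have a common eigenvector with squared eigenvalues $e^{u_i}$ and $e^{v_i(u)}$. The function $v_i$ is odd in $u_i$ and even in the other variables, $\chi_u$ is even in each variable, and
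\[
v_i(u)=\tau_iu_i+O(|u|^2),\qquad \tau_i\notin\R,
\]
where $\tau_i$ is the shape of the cusp. For long $\gamma$, the equations $p_iu_i+q_iv_i(u)=2\pi\ii$ have a unique small solution $u(\gamma)$. It gives the holonomy of $M(\gamma)$, all its coordinates are non-zero, and it tends to $0$ as all $\gamma_i$ tend to infinity.

Let $\widehat X$ be the Zariski closure of the points $(\chi_u,e^{u},e^{v(u)})$ in $X_0\times\Gm^{2k}$. It is a component of the variety of triples $(\chi,\mu,\lambda)$ satisfying
\[
\chi(m_i^al_i^b)^2=\mu_i^a\lambda_i^b+2+\mu_i^{-a}\lambda_i^{-b}\qquad(a,b\in\Z,\ 1\le i\le k).
\]
So it is an irreducible affine variety over $\Qbar$, and $u$ is a local coordinate on it at $u=0$.

Let $\X$ be the product of $\widehat X$ with its complex conjugate. It has a smooth base point $o$, with local coordinates $w=(w_1,\dots,w_{2k})$. The filling $M(\gamma)$ determines the point
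\[
x(\gamma)\in\X,\qquad\text{with coordinates }\bigl(u(\gamma),\overline{u(\gamma)}\bigr).
\]

\begin{theorem}\label{thm:general}
Let $Z\subseteq\X\times(\PP^1)^k$ be Zariski closed and defined over $\Qbar$. There are a number $L$ and finitely many families such that an $L$--long coefficient $\gamma$ satisfies $(x(\gamma),[\gamma])\in Z$ if and only if it lies in one of them. If $Z$ is a proper subset, then the families are proper.
\end{theorem}

The following notation treats the two factors of $\X$ alike. Let $\epsilon\colon\X\to\Gm^{4k}$ be the projection to the eigenvalues. It is an immersion at $o$, and $\epsilon(o)=1$. The character lattice of $\Gm^{4k}$ is $P=P_1\oplus\dots\oplus P_{2k}$, where $P_{k+i}$ is a second copy of $P_i$. Put $\tau_{k+i}=\overline{\tau_i}$.

For $e\in P$, let $\ell_e$ be the branch of $\log\epsilon(x)^e$ that vanishes at $o$, and extend this linearly to $e\in P\otimes\R$. If $e=\sum(a_jm_j+b_jl_j)$, then $d\ell_e(o)=\sum(a_j+b_j\tau_j)\,dw_j$. Since no $\tau_j$ is real, the map
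\[
\theta\colon P\otimes\R\to\C^{2k},\qquad\theta(e)=(a_j+b_j\tau_j)_j,
\]
is an isomorphism of real vector spaces. Given $\gamma$, put $\gamma_{k+i}=-\gamma_i\in P_{k+i}$, and let $g_j\ne0$ be the $j$-th coordinate of $\theta(\gamma_j)$. The filling equations become
\begin{equation}\label{eq:fill}
\ell_{\gamma_j}(x(\gamma))=2\pi\ii\qquad(1\le j\le2k).
\end{equation}
In particular $x(\gamma)$ is an isolated solution of $\epsilon(x)^{\gamma_j}=1$, and so it is an algebraic point.

\section{Cohomology}
\label{sec:cohomology}

For a pair $(\rho,\rho')\in\Rep_0\times\overline{\Rep_0}$, consider the self-dual nine-dimensional $\Gamma$--module
\[
V=\Ad\rho\otimes\Ad\rho'.
\]
If $\rho$ is the holonomy of a closed manifold $N$, then $\mathfrak{sl}_4\C=\Ad\rho\oplus\Ad\overline\rho\oplus(\Ad\rho\otimes\Ad\overline\rho)$. The first two summands have no first cohomology, by Calabi--Weil rigidity. Hence $f(N)=\dim H^1(\pi_1N;V)$ with $\rho'=\overline\rho$.

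We use the following consequence of Poincar\'e duality throughout. For a module with an invariant non-degenerate symmetric form, $\dim H^1(P_i;V)=2\dim V^{P_i}$, and the image of
\begin{equation}\label{eq:res}
H^1(\Gamma;V)\longrightarrow\textstyle\bigoplus_iH^1(P_i;V)
\end{equation}
is Lagrangian.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:general}]
Every $V^{P_i}$ is non-zero. Let $\X^\circ\subset\X$ be the Zariski open set where both characters are irreducible and every $V^{P_i}$ is a line. It contains $o$, because there $P_i$ is Zariski dense in a product of two unipotent groups. By self-duality the coinvariants $V_{P_i}$ are also lines on $\X^\circ$. Define
\[
\varphi(x,[\gamma])=\dim\{z\in Z^1(\Gamma;V): p_iz(m_i)+q_iz(l_i)\text{ vanishes in }V_{P_i}\text{ for all }i\}-9 .
\]
Up to the constant, this is the dimension of the kernel of a map of vector bundles over the corresponding pairs of representations. So $\varphi$ is upper semicontinuous on $\X^\circ\times(\PP^1)^k$, and the sets $\{\varphi\ge r\}$ are defined over $\Qbar$.

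Let $\gamma$ be long and $x=x(\gamma)$. The cocycles of $\pi_1M(\gamma)$ are the cocycles of $\Gamma$ with $z(\gamma_i)=0$ for all $i$. Since $\gamma_i$ acts trivially, $z(\gamma_i)$ lies in $V^{P_i}$. Since $P_i$ acts diagonalisably, $V^{P_i}$ maps isomorphically to $V_{P_i}$, and the image of $z(\gamma_i)$ is that of $p_iz(m_i)+q_iz(l_i)$. Finally $V^\Gamma=0$ by Borel density. Therefore
\[
f(M(\gamma))=\varphi(x(\gamma),[\gamma]).
\]
Let $d(M)$ be the minimum of $\varphi$. Apply Theorem~\ref{thm:general} to the closures of the finitely many non-empty sets $\{\varphi\ge r\}$ with $r>d(M)$. That $d(M)\ge0$ is shown next.
\end{proof}

\begin{lemma}\label{lem:d}
The number $d(M)$ is the dimension of the kernel of \eqref{eq:res} for a general pair $(\rho,\rho')$. Moreover,
\[
d(M)\le\dim Z^1(\Gamma;V)-9-k\qquad\text{for every }(\rho,\rho')\in\Rep_0\times\overline{\Rep_0}.
\]
\end{lemma}

\begin{proof}
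For a general pair, $V^\Gamma=0$ and $H^1(P_i;V)=\Hom(P_i,V_{P_i})\cong\C^2$. A Lagrangian in $(\C^2)^k$ is transverse to one of the $2^k$ coordinate Lagrangians. So for general slopes the $k$ conditions in the definition of $\varphi$ cut the image of \eqref{eq:res} down to zero. Thus $d(M)$ is the general dimension of the kernel, which is $\dim Z^1(\Gamma;V)-9-k$. The dimension of $Z^1$ is upper semicontinuous, and the inequality follows.
\end{proof}

\section{Heights}
\label{sec:heights}

In this section varieties are defined over $\Qbar$, and $h$ is the absolute logarithmic Weil height. A sequence in an irreducible variety is \emph{generic} if each proper closed subset contains only finitely many of its terms. For $y\in\Gm^n(\Qbar)$, the function $e\mapsto h(y^e)$ extends to a seminorm on $\R^n$ that is at most $|e|_1\,h(y)$. Let $\rk y$ be the rank of the multiplicative group generated by the coordinates of $y$.

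The first proposition is a local version of Habegger's argument in \cite{Hab}.

\begin{proposition}\label{prop:height}
Let $y_\nu$ be a generic sequence in an irreducible variety $Y\subseteq\Gm^n$ of dimension $r\ge1$. Let $\delta_1,\dots,\delta_r\in\R^n$ be such that the forms $\sum_j\delta_{ij}\,d\log y_j$ are independent at some smooth point of $Y$. Suppose that $\delta_i=\lim\delta_i^\nu$, where $\delta_i^\nu$ is a real multiple of an integer vector $e$ with $y_\nu^e=1$. Then $h(y_\nu)$ is bounded.
\end{proposition}

\begin{proof}
For a large integer $Q$, choose $e_i\in\Z^n$ with $|e_i-Q\delta_i|_1\le n$, and let $\psi=(y^{e_1},\dots,y^{e_r})\colon Y\to\Gm^r$. Below, $c_1,c_2,\dots$ are positive and independent of $Q$.

Near the given smooth point, $Q^{-1}\log\psi$ converges uniformly to a local biholomorphism as $Q\to\infty$. So $\log\psi$ maps a fixed neighbourhood biholomorphically onto a set containing a ball of radius $c_1Q$. This ball contains at least $c_2Q^r$ points that are congruent modulo $(2\pi\ii\,\Z)^r$. Hence $\deg\psi\ge c_2Q^r$.

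Let $A$ and $B$ be the two hyperplane classes on the closure of the graph of $\psi$ in $\PP^n\times\PP^r$. Then $B^r=\deg\psi$, and $A\cdot B^{r-1}\le c_3Q^{r-1}$ by B\'ezout's theorem. Siu's criterion \cite[Theorem 2.2.15]{Laz} states that, for nef classes, $B-tA$ is big if $B^r>rt\,A\cdot B^{r-1}$. So $B-c_4QA$ is big, and outside a proper closed subset of $Y$ we have
\[
h(\psi(y))\ge c_4Q\,h(y)-C_Q .
\]
On the other hand, the seminorm of $y_\nu$ vanishes on $\delta_i^\nu$. For fixed $Q$ and large $\nu$, this gives
\[
h(\psi(y_\nu))\le\sum_i|e_i-Q\delta_i^\nu|_1\,h(y_\nu)\le2nr\,h(y_\nu).
\]
Now take $Q>2nr/c_4$.
\end{proof}

The second proposition combines \cite[Lemma 8.1]{BMZ} with an induction from \cite{HaP}. We include the proof, which rests on two published theorems.
\begin{itemize}
\item (Delsinne \cite[Th\'eor\`eme 1.6]{Del}.) If $t_1,\dots,t_s$ are multiplicatively independent algebraic numbers and $\eta>0$, then $\prod h(t_i)\ge c(s,\eta)\,[\Q^{ab}(t):\Q^{ab}]^{-1-\eta}$.
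\item (Poizat \cite[Corollaire 3.7]{Poi}; see also \cite{HaP}.) For an irreducible $A\subseteq Y\subseteq\Gm^n$, let $T_A$ be the smallest subtorus with a coset containing $A$, and put $\Delta(A)=\dim T_A-\dim A$. Call $A$ \emph{maximal} if $\Delta(A')>\Delta(A)$ whenever $A'$ is irreducible and $A\subsetneq A'\subseteq Y$. For fixed $Y$, only finitely many subtori $T_A$ arise from maximal $A$.
\end{itemize}

\begin{proposition}\label{prop:unlikely}
Let $Y\subseteq\Gm^n$ be closed, of dimension at most $r$. A set of points $y\in Y(\Qbar)$ of bounded height with $\rk y<n-r$ is contained in a finite union of proper algebraic subgroups.
\end{proposition}

\begin{proof}
Pass to an irreducible component of the closure of the set, and lower $r$ if necessary. It suffices to rule out the following situation: $Y$ is irreducible of dimension $r$, lies in no proper algebraic subgroup, and contains a generic sequence of bounded height with $\rk y_\nu<n-r$. This is clearly impossible if $r=0$, and we induct on $r$.

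Let $y=y_\nu$ have degree $D$, and let $\Lambda=\{e\in\Z^n:y^e=1\}$. We first claim that
\begin{equation}\label{eq:covol}
\covol\Lambda\ll_\eta D^{1+\eta}.
\end{equation}
Write the group generated by the coordinates of $y$ as $\langle\zeta\rangle\times\langle t_1,\dots,t_s\rangle$, where $\zeta$ has order $m$. Choose the basis $t_i$ to be reduced for the height, so that $h(\prod t_i^{a_i})\gg\sum|a_i|h(t_i)$. Let $a_i\in\Z^n$ list the exponents of $t_i$ in the coordinates of $y$. Then $|a_i|\ll1/h(t_i)$, and $\Lambda$ has index $m$ in the lattice orthogonal to the $a_i$. By Delsinne's theorem,
\[
\covol\Lambda\le m\prod|a_i|\ll m\,(D/\phi(m))^{1+\eta}\ll D^{1+\eta}.
\]

The lattice $\Lambda$ has rank at least $r+1$. Let $e_1,\dots,e_r$ realise its first $r$ successive minima, and let $A$ be a component of $Y\cap\{y^{e_1}=\dots=y^{e_r}=1\}$ through $y$, of largest dimension. If $A$ is a point, then the theorems of B\'ezout and Minkowski give
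\[
D\ll|e_1|\cdots|e_r|\ll(\covol\Lambda)^{r/(r+1)}.
\]
With \eqref{eq:covol} this bounds $D$, so by Northcott's theorem it happens for only finitely many $\nu$. We may therefore assume that $\dim A\ge1$.

Let $\kappa(A)$ be the rank of the group of values of the characters that are constant on $A$. The smallest algebraic subgroup containing $A$ has dimension $\dim T_A+\kappa(A)$, which is at most $n-r$. Thus
\begin{equation}\label{eq:defect}
\Delta(A)+\kappa(A)<n-r .
\end{equation}
Enlarge $A$ to a maximal subvariety without increasing $\Delta$. This cannot increase $\kappa$, so \eqref{eq:defect} persists. By Poizat's theorem we may assume that $T_A=T$ does not depend on $\nu$.

Let $\pi\colon\Gm^n\to\Gm^n/T$ be the quotient map, and let $Y'$ be the closure of $\pi(Y)$. By maximality, $A$ is a component of the fibre of $\pi|_Y$ through $y$. Since the sequence is generic, $\dim Y'=r-\dim A<r$ for large $\nu$. Now \eqref{eq:defect} reads
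\[
\rk\pi(y)=\kappa(A)<\dim(\Gm^n/T)-\dim Y'.
\]
The points $\pi(y_\nu)$ are generic in $Y'$ and have bounded height, and $Y'$ lies in no proper algebraic subgroup. This contradicts the induction hypothesis.
\end{proof}

\section{Families}
\label{sec:families}

Let $\gamma^\nu$ be a sequence of coefficients with $\min_i|\gamma_i^\nu|\to\infty$ and $(x(\gamma^\nu),[\gamma^\nu])\in Z$. Write $x_\nu=x(\gamma^\nu)$ and $y_\nu=\epsilon(x_\nu)$. Let $W\subseteq\X$ be minimal among the closed subsets over $\Qbar$ that contain infinitely many $x_\nu$. Then $W$ is irreducible, and after passing to a subsequence $x_\nu$ is generic in $W$. Since $x_\nu\to o$ and $x_\nu\ne o$, the variety $W$ contains $o$ and has dimension $r\ge1$. Both lemmata below allow passage to a further subsequence.

\begin{lemma}\label{lem:special}
There is a finite system of equations of type (i), satisfied by all $\gamma^\nu$, such that $x(\gamma)\in W$ for every sufficiently long solution $\gamma$. If the system is empty, then $W=\X$.
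\end{lemma}

\begin{lemma}\label{lem:slopes}
We have $W\times\{[\gamma^\nu]\}\subseteq Z$ for all $\nu$.
\end{lemma}

We first explain how they imply the general theorem.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\mathcal S_L$ be the set of $L$--long $\gamma$ with $(x(\gamma),[\gamma])\in Z$. The Zariski closures of the sets $\mathcal S_L$ in $\C^{2k}$ decrease with $L$, so they stabilise. Let $C$ be an irreducible component of the stable closure. Then $C\cap\mathcal S_L$ is dense in $C$ for every $L$. So we may choose a sequence $\gamma^\nu$ as above that is generic in $C$, and it stays generic on passing to subsequences.

Take the equations of Lemma~\ref{lem:special} together with the condition $W\times\{[\gamma]\}\subseteq Z$. The latter is given by multihomogeneous equations over $\Qbar$, and on integer points these are equivalent to rational ones. So we have defined a family. It contains all $\gamma^\nu$, and hence all filling coefficients in $C$. Conversely, every sufficiently long member $\gamma$ of the family has $x(\gamma)\in W$, and hence $(x(\gamma),[\gamma])\in Z$. Do this for each of the finitely many components $C$.

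If a family has no equations, then $W=\X$ and $\X\times(\PP^1)^k\subseteq Z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:special}]
We may assume that $\gamma_j^\nu/|\gamma_j^\nu|\to\delta_j$ for each $j$, and that $\gamma_j^\nu\ne\pm\gamma_j^{\nu'}$ whenever $\nu\ne\nu'$. The $2k$ functions $\ell_{\delta_j}$ are local coordinates at $o$. So some $r$ of them are local coordinates on $W$ at a general point near $o$. Let $Y$ be the closure of $\epsilon(W)$, which has dimension $r$. Proposition~\ref{prop:height} applies to $Y$, and shows that $h(y_\nu)$ is bounded.

Let $T$ be the smallest algebraic subgroup containing $Y$. It is a subtorus, because $Y$ is irreducible and contains $1$. Let $\Lambda\subseteq P\otimes\Q$ be spanned by the characters that are trivial on $T$, and let $D_\nu$ be the rational span of $\gamma_1^\nu,\dots,\gamma_{2k}^\nu$. Put $s=2k-r$. By \eqref{eq:fill},
\begin{equation}\label{eq:rank}
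\rk y_\nu\le\dim T-\bigl(2k-\dim(D_\nu\cap\Lambda)\bigr).
\end{equation}
As $y_\nu$ is generic in $Y$, Proposition~\ref{prop:unlikely}, applied in $T$, gives $\dim(D_\nu\cap\Lambda)\ge s$ for large $\nu$. Since $D_\nu\cap D_{\nu'}=0$, it follows that $\dim\Lambda\ge2s$.

For $e\in\Lambda$, the function $\ell_e$ vanishes on $W$ near $o$. So the complex span $\Pi$ of $\theta(\Lambda)$ has dimension at most $s$. As $\theta$ is injective over $\R$, all these inequalities are equalities:
\begin{equation}\label{eq:equal}
\dim_\C\Pi=s,\qquad\theta(\Lambda\otimes\R)=\Pi,\qquad\dim(D_\nu\cap\Lambda)=s .
\end{equation}
If $s=0$, then $W=\X$ and we are done. Assume that $s>0$.

Let $S_\nu=\{\alpha\in\Q^{2k}:\sum\alpha_j\gamma_j^\nu\in\Lambda\}$. By \eqref{eq:equal}, $S_\nu\otimes\C=\diag(g^\nu)^{-1}\Pi$. Let $(\pi_{ij})$ be the reduced row echelon basis of $\Pi$, with each row indexed by its pivot column $i$. The reduced row echelon basis of $S_\nu$ then has the entries
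\[
c_{ij}^\nu=\pi_{ij}\,g_i^\nu/g_j^\nu,
\]
and these must be rational.

Suppose that $i\ne j$ and $\pi_{ij}\ne0$. Multiplication by $\pi_{ij}$ takes two independent vectors $g_i^\nu$ of $\Q+\Q\tau_i$ into $\Q+\Q\tau_j$. So it induces a rational similarity $P_i\otimes\Q\to P_j\otimes\Q$, which takes $\gamma_i^\nu$ to $c_{ij}^\nu\gamma_j^\nu$. Both $\gamma_i^\nu$ and $\gamma_j^\nu$ are primitive, so $c_{ij}^\nu$ takes only finitely many values. We may thus assume that $c_{ij}^\nu=c_{ij}$ and $S_\nu=S$ are constant. Our system is
\begin{equation}\label{eq:system}
\pi_{ij}\,g_i=c_{ij}\,g_j\qquad\text{for all }i\ne j\text{ with }\pi_{ij}\ne0 .
\end{equation}

The indices $i$ and $j$ in such an equation belong to different cusps. Otherwise $\tau_j=\overline{\tau_i}$, so the linear map taking $\gamma_i^\nu$ to $\gamma_j^\nu$ would have negative determinant, whereas it is minus the identity. Hence the equations are of type (i). Evaluating $\ell_e$ at $x_\nu$ for $e=\sum\alpha_j\gamma_j^\nu$, and using \eqref{eq:fill}, gives
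\begin{equation}\label{eq:sum}
\textstyle\sum_j\alpha_j=0\qquad\text{for all }\alpha\in S .
\end{equation}
So every row of $(\pi_{ij})$ has a non-zero entry besides its pivot, and the system is not empty.

Now let $\gamma$ be any solution of \eqref{eq:system}. Then $\diag(g)(S\otimes\C)=\Pi$, so by \eqref{eq:equal} we have $\sum\alpha_j\gamma_j\in\Lambda$ for all $\alpha\in S$. Consider the map $\Psi=(\ell_{\gamma_j}/g_j)_j$. Since $|q_j/g_j|\le1/|\mathrm{Im}\,\tau_j|$, we have $\Psi(w)=w+O(|w|^2)$ uniformly in $\gamma$. So $\Psi^{-1}$ is defined on a ball $B$ that is independent of $\gamma$. The map $\Psi$ takes the germ of $W$ at $o$ into the $r$--dimensional subspace
\[
\Pi^\perp=\{z:\textstyle\sum_j\alpha_jg_jz_j=0\text{ for all }\alpha\in S\}.
\]
Hence the connected $r$--dimensional complex manifold $\Psi^{-1}(B\cap\Pi^\perp)$ has an open subset in $W$, and so it lies in $W$. For long $\gamma$, the point $(2\pi\ii/g_j)_j$ lies in $B$, and it lies in $\Pi^\perp$ by \eqref{eq:sum}. Its preimage under $\Psi$ is $x(\gamma)$.
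\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slopes}]
We keep the subsequence and the notation of the previous proof. Let $K$ be a number field over which $\X$, $W$ and $Z$ are defined. Restrict one of the finitely many equations of $Z$ to $W$, and write it as
\[
\sum_{a=1}^nF_a(x)\,c_a(\gamma)=0,
\]
where the $F_a\in K[W]$ are linearly independent and the $c_a$ are polynomials over $K$. We must show that all $c_a(\gamma^\nu)$ vanish for large $\nu$. Suppose that this fails for infinitely many $\nu$, and consider only these.

All conjugates of $x_\nu$ over $K$ satisfy the same non-trivial linear relation among the $F_a$. So every $n$--tuple $(x^{(1)},\dots,x^{(n)})$ of conjugates is a zero of $\det(F_a(x^{(b)}))$. This determinant is a non-zero function on $W^n$. Hence the images $(y^{(1)},\dots,y^{(n)})\in T^n$ of all these tuples lie in a fixed closed set of dimension at most $nr-1$. They have bounded height, and by \eqref{eq:rank} and \eqref{eq:equal} they have rank at most $n\dim T-nr$. By Proposition~\ref{prop:unlikely}, each of them satisfies one of finitely many fixed relations
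\begin{equation}\label{eq:relation}
\textstyle\prod_b\bigl(y^{(b)}\bigr)^{e_b}=1,
\end{equation}
where $e_1,\dots,e_n$ are characters of $T$, not all trivial.

A non-trivial character $e$ of $T$ is not constant on $Y$. So the sequence $y_\nu^e$ takes each value only finitely often. It has bounded height, and therefore $[K(y_\nu^e):K]\to\infty$ by Northcott's theorem. Now choose the $n$ conjugates independently and uniformly at random. If $e_b$ is non-trivial, then \eqref{eq:relation} holds with probability at most $1/[K(y_\nu^{e_b}):K]$, as one sees by fixing the other conjugates. So for large $\nu$ some tuple satisfies none of the relations. This is a contradiction.
\end{proof}

\section{Rigidity}
\label{sec:rigidity}

The pair $(\rho,\rho')$ in Lemma~\ref{lem:d} need not consist of complex conjugates. We use this freedom to show that $d(M)$ vanishes in cases where nothing is known about the projective deformations of $M$ itself. Call $X_0$ \emph{real} if $\overline{X_0}$ agrees with $X_0$ up to multiplication by a homomorphism $\Gamma\to\{\pm1\}$.

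\begin{proposition}\label{prop:criteria}
Each of the following conditions implies that $d(M)=0$.
\begin{enumerate}
\item[(a)] The map \eqref{eq:res} is injective for $(\rho_0,\overline{\rho_0})$. This is the hypothesis of \cite{HP}.
\item[(b)] The component $\Rep_0$ contains a representation $\sigma$ into $\SU(2)$ for which no $\sigma(P_i)$ is central.
\item[(c)] The manifold $M$ has one cusp, $b_1(M)=1$, and $X_0$ is real.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Every $V^{P_i}$ is a line, so $\dim H^1(\Gamma;V)=k$. Apply Lemma~\ref{lem:d}.

(b) Take the pair $(\rho_0,\overline\sigma)$. On $P_i$, the module $\Ad\rho_0$ is unipotent with a single invariant line, and $\Ad\overline\sigma$ is the sum of the trivial character and two non-trivial ones. So $V^{P_i}$ is a line, and it suffices to show that \eqref{eq:res} is injective.

The Matsushima--Murakami formula and Raghunathan's positivity give
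\[
\|d\omega\|^2+\|d^*\omega\|^2\ge c\,\|\omega\|^2
\]
for compactly supported 1--forms on $M$ with values in $\Ad\rho_0$; see \cite{MFP}. The proof is a local computation, so it is unaffected by tensoring with a flat unitary bundle. As $M$ is complete, the Andreotti--Vesentini argument (see again \cite{MFP}) shows that every closed square-integrable 1--form with values in $V$ is exact. A class in the kernel of \eqref{eq:res} has a compactly supported representative, so it is zero.

(c) Write $Z^1_0(V)$ for the space of cocycles that vanish on $P_1$. Its dimension is $\dim V^{P_1}-\dim V^\Gamma$ plus the dimension of the kernel of \eqref{eq:res}. By Lemma~\ref{lem:d} this is $d(M)+1$ for a general pair, and so it is at least $d(M)+1$ for every pair. Fix a small $u\ne0$. Since $X_0$ is real, this bound applies to the modules
\[
V_t=\Ad\rho_{u+t}\otimes\Ad\rho_u .
\]

We have $V_0=\Sym^4\rho_u\oplus\Sym^2\rho_u\oplus\C$. By Menal-Ferrer and Porti \cite{MFP}, $H^1(\Gamma;\Sym^n\rho_0)$ is one-dimensional for $n=2,4$. By semicontinuity, $H^1(\Gamma;\Sym^n\rho_u)$ has dimension at most one, and by duality its image in $H^1(P_1;\Sym^n\rho_u)$ has dimension one. Together with $b_1(M)=1$, this shows that \eqref{eq:res} is injective for $V_0$. Hence $\dim Z^1_0(V_0)=3-1=2$.

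Suppose that $d(M)\ge1$. Then the spaces $Z_0^1(V_t)$ have constant dimension two for small $t$, so they form a holomorphic vector bundle. Let $\xi_t\in V_t$ be the tensor product of root vectors of opposite sign for $P_1$, chosen holomorphically in $t$. Then
\[
p\cdot\xi_t=e^{\ell_p(u+t)-\ell_p(u)}\,\xi_t\qquad(p\in P_1),
\]
where $\ell_{m_1}(u)=u$ and $\ell_{l_1}(u)=v_1(u)$. The coboundary $\partial\xi_0$ lies in $Z^1_0(V_0)$, so it extends to a holomorphic section $z_t$ of the bundle. The limit
\[
z=\lim_{t\to0}(\partial\xi_t-z_t)/t
\]
is a cocycle for $V_0$, and $z(p)=\ell_p'(u)\,\xi_0$ for $p\in P_1$.

The Killing form is an invariant linear map $V_0\to\C$ that does not vanish on $\xi_0$. Composing it with $z$ and rescaling gives a homomorphism $\Gamma\to\C$ with $m_1\mapsto1$ and $l_1\mapsto v_1'(u)$. The number $v_1'(u)$ is close to $\tau_1$, so it is not real, and the homomorphism is injective on $P_1$. This contradicts $b_1(M)=1$.
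\end{proof}

\begin{theorem}\label{thm:examples}
Let $M$ be a hyperbolic two-bridge knot complement or a hyperbolic once-punctured torus bundle. Then all but finitely many Dehn fillings of $M$ are rigid. The same holds for every one-cusped $M$ satisfying one of the conditions of Proposition~\ref{prop:criteria}.
\end{theorem}

\begin{proof}
The last statement follows from Corollary~\ref{cor:one}. Both classes of manifolds have one cusp and $b_1=1$, so it remains to show that $X_0$ is real.

For a two-bridge knot of determinant $p$, the irreducible characters lie on Riley's plane curve $\Phi(x,y)=0$, where $x$ is the trace of a meridian \cite{Ril}. The polynomial $\Phi$ has integer coefficients, and it is monic of degree $(p-1)/2$ in $y$. The roots of $\Phi(0,y)$ correspond to the $(p-1)/2$ binary dihedral characters, so they are real and simple. The factor of $\Phi$ that defines $X_0$ vanishes at one of these roots, and so does its complex conjugate. As the root is simple, the two factors coincide.

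Now let $M$ be a bundle with fibre group $F=\langle a,b\rangle$ and monodromy $\phi$, which acts on homology with eigenvalues $\lambda^{\pm1}$, where $|\lambda|>1$. The characters of $F$ form $\C^3$. Let $Y\subset\C^3$ be the closure of the restriction of $X_0$ to $F$. It is fixed pointwise by $\phi$, and it is a curve because the trace $\kappa$ of $[a,b]$ is not constant on it.

The function $\kappa$ has a pole at every point at infinity of $Y$. Otherwise, Culler--Shalen theory \cite{CS} associates to a corresponding ideal point of $X_0$ an essential surface that is closed or has the boundary slope of the fibre. By the classification of Floyd and Hatcher \cite{FH}, this surface is a union of fibres. Then all traces of $F$ are finite at the ideal point, which is absurd.

Hence $Y$ meets the surface $\kappa=2$ of reducible characters at some point $y$. This surface is the quotient of $\Gm^2$ by inversion. The fixed points of $\phi$ on it come from torsion points, so $y$ is real. If $y$ is a smooth point of the surface, then $d\phi_y$ has eigenvalues $\pm\lambda,\pm\lambda^{-1},1$. If $y$ is one of the four nodes, then the eigenvalues are $\lambda^2,\lambda^{-2},1$. In both cases the fixed locus of $\phi$ has a one-dimensional tangent space at $y$, so it contains only one curve through $y$. Therefore $\overline Y=Y$. An irreducible representation of $F$ has at most one extension to $\Gamma$ up to sign, so $X_0$ is real.
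\end{proof}

\section{Heegaard splittings}
\label{sec:heegaard}

Let $H$ be a handlebody of genus $g\ge3$ with boundary $\Sigma$, and let $\Y$ be the smooth connected variety of irreducible $\SL_2\C$--characters of $\pi_1\Sigma$. We need two facts about $\Y$.
\begin{itemize}
\item It is simply connected. Indeed, it is homeomorphic with the moduli space of stable Higgs bundles \cite{Hit}. This contains as a dense Zariski open set the cotangent bundle of the moduli space of stable bundles with trivial determinant, which is simply connected for $g\ge3$ \cite{DU}.
\item The Hamiltonian flow of the trace of a simple closed curve $c$ is the \emph{twist flow}, which reglues a representation $\rho$ along $c$ by elements of the centraliser of $\rho(c)$ \cite{Go}. The traces of finitely many simple closed curves generate the coordinate ring \cite{GX}, so their twist vector fields span every tangent space of $\Y$.
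\end{itemize}

Fix a finite set $\mathcal C$ of simple closed curves whose twist fields span in this sense, none of which bounds a disc in $H$. The last condition can be arranged by applying a mapping class. Let $c_1,c_2,\dots$ be any sequence in $\mathcal C$ in which every member of $\mathcal C$ occurs infinitely often. A \emph{round} is an interval of indices in which every member occurs. Put
\[
N(n_1,\dots,n_k)=H\cup_\phi H,\qquad\phi=T_{c_k}^{n_k}\cdots T_{c_1}^{n_1},
\]
where $T_c$ is the Dehn twist about $c$. If $\mathcal C$ contains generators of the mapping class group, then every closed 3--manifold of Heegaard genus at most $g$ is of this form.

These manifolds are the $1/n_j$--fillings of the complement $M_k$ of the link $\bigcup_jc_j\times\{j\}$ in $H\cup(\Sigma\times[0,k+1])\cup H$. The manifold $M_k$ is hyperbolic if, for instance, consecutive curves fill $\Sigma$, and $c_1$ and $c_k$ have distance at least three from the disc set of $H$ in the curve graph. In that case the surfaces $(\Sigma\setminus c_j)\times\{j\}$ cut $M_k$ into acylindrical pared manifolds, and Thurston's hyperbolisation theorem applies. One can achieve this for all odd $k$ by taking every other $c_j$ to be a fixed distant curve.

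\begin{theorem}\label{thm:heegaard}
If $k$ is sufficiently large and $M_k$ is hyperbolic, then $d(M_k)=0$. Consequently, there are a number $L$ and a non-zero polynomial $c$ such that $N(n_1,\dots,n_k)$ is hyperbolic and rigid whenever all $|n_j|>L$ and $c(n_1,\dots,n_k)\ne0$.
\end{theorem}

We first describe the representations of $\pi_1M_k$. The group $\pi_1(\Sigma\times I\setminus c)$ is obtained from $\pi_1\Sigma$ by adjoining an element that commutes with $c$. So a representation is a sequence $(\varrho_0,z_1,\dots,z_k)$ with the following properties: $\varrho_0$ factors through $\pi_1H$; the matrix $z_j$ commutes with $\varrho_{j-1}(c_j)$; the representation $\varrho_j$ is $\varrho_{j-1}$ reglued by $z_j$; and $\varrho_k$ factors through $\pi_1H$.

Let $A_j$ be the variety of initial segments $(\varrho_0,z_1,\dots,z_j)$ in which no $\varrho_{i-1}(c_i)$, $i\le j$, is central. Let $B_j$ be the analogous variety of final segments from level $j$ to level $k$. Both map to $\Hom(\pi_1\Sigma,\SL_2\C)$ by $\varrho_j$. Their fibre product $\Rep$ is the open subset of $\Hom(\pi_1M_k,\SL_2\C)$ on which no $c_i$ is central. It contains the hyperbolic holonomy.

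Choose an irreducible representation $\pi_1H\to\SU(2)$ for which no member of $\mathcal C$ is central. Setting all $z_j=1$ gives a unitary point $\sigma\in\Rep$. The map $A_j\to A_{j-1}$ is smooth of relative dimension one onto an open set. Its fibres are connected wherever the trace of $c_j$ is not $\pm2$, as is the case at $\sigma$. So $A_j$ is smooth and irreducible of dimension $3g+j$, and likewise $B_j$ is smooth and irreducible. If $[1,j]$ contains a round, then $A_j\to\Hom(\pi_1\Sigma,\SL_2\C)$ is a submersion at $\sigma$, because the twist fields span. The same holds for $B_j$ if $[j+1,k]$ contains a round.

\begin{lemma}\label{lem:connected}
There is $j_0$, independent of $k$, such that for $j\ge j_0$ the map from $A_j$ to $\Y$ is dominant with irreducible general fibre.
\end{lemma}

\begin{lemma}\label{lem:dominant}
If $k$ is large and $M_k$ is hyperbolic, then there is $j\ge j_0$ such that $[j+1,k]$ contains a round and $\varrho_j$ maps $\Rep_0$ dominantly to $\Y$.
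\end{lemma}

In both statements the maps to $\Y$ are defined where $\varrho_j$ is irreducible. We take $j_0$ so large that $[1,j_0]$ contains a round.

\begin{proof}[Proof of Theorem \ref{thm:heegaard}]
Take $j$ as in Lemma~\ref{lem:dominant}. The irreducible representations of $\pi_1\Sigma$ form a principal $\PGL_2\C$--bundle over $\Y$. So by Lemma~\ref{lem:connected}, over a dense open set of them, the map from $A_j$ is smooth with irreducible fibres. The part of $\Rep$ over this set is then smooth with irreducible fibres over an open subset of $B_j$, and so it is irreducible. Hence only one component of $\Rep$ dominates $\Y$ at level $j$.

The component $\Rep_0$ does so. Since both $A_j$ and $B_j$ are submersive at $\sigma$, the component through $\sigma$ does so too. Thus $\sigma\in\Rep_0$, and $d(M_k)=0$ by Proposition~\ref{prop:criteria}(b). By Theorem~\ref{thm:main}, the slopes of the long infinitesimally flexible fillings lie on a hypersurface, and this gives the polynomial $c$.
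\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:connected}]
The map is dominant after the first round. Let $K_j$ be the algebraic closure of $\C(\Y)$ in $\C(A_j)$, and let $\Y_j\to\Y$ be the normalisation of $\Y$ in $K_j$. Since $A_j$ is smooth, its map to $\Y$ factors through $\Y_j$. The degree of $\Y_j$ over $\Y$ is the number of components of a general fibre.

Setting $z_{j+1}=1$ maps an open subset of $A_j$ into $A_{j+1}$ over $\Y$, and this embeds $K_{j+1}$ in $K_j$. So the covers $\Y_j$ are eventually all identified with a single cover $\Y_\infty$. For such $j$, varying $z_{j+1}$ gives a holomorphic lift, through a general point of $\Y_\infty$, of the flow line of $c_{j+1}$.

Suppose that a component of the branch divisor were not tangent to this flow. Then general flow lines would cross it transversally at general points, and they could not be lifted to a ramified sheet. So the branch divisor is tangent to the twist fields of all members of $\mathcal C$. These fields span, so the divisor is empty. By purity of the branch locus the cover is unramified, and since $\Y$ is simply connected it is trivial.
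\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dominant}]
Let $Z_j$ be the closure of the image of $\Rep_0\cap\Rep$ in $A_j$. The codimension of $Z_j$ does not decrease with $j$, and for $j=k$ it is $(3g+k)-(k+3)=3g-3$. So it increases at most $3g-3$ times. Let $Y_j$ be the closure of the image of $Z_j$ in $\Y$. For $1\le j<k$ this is non-empty, because the hyperbolic holonomy sends $c_j$ and $c_{j+1}$ to parabolics of different cusps, which have no common fixed point.

Suppose that the codimension does not increase at step $j$. The trace of $c_j$ is not constant on $\Rep_0$, so $Z_j$ contains the whole fibre of $A_j\to A_{j-1}$ over a general point of $Z_{j-1}$. Hence $Y_j$ contains $Y_{j-1}$ and is invariant under the twist flow of $c_j$.

If $k$ is large, then there are $6g-5$ consecutive rounds after $j_0$, followed by a further round, during which the codimension is constant. The irreducible varieties $Y_j$ increase along these rounds, and $\dim\Y=6g-6$. So they are constant during one of them. There $Y_j$ is invariant under all the twist flows, and therefore $Y_j=\Y$.
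\end{proof}

\section{Conclusion}
\label{sec:conclusion}

A long Dehn filling deforms to first order for one of two reasons. Either $d(M)>0$ and all long fillings of $M$ do so, or its coefficients satisfy one of finitely many proper systems of equations. For a knot in a homology sphere, the first reason requires a canonical curve that is not real, and the second accounts for only finitely many fillings.

Several questions remain. We have not estimated the constant $L$, and so we do not list the exceptional fillings of any particular manifold. Our results on flexibility concern first-order deformations, which need not integrate. Our results on rigidity are local, and do not exclude convex projective structures far from the hyperbolic one.

The main open problem is to find a topological meaning for $d(M)$. A closed totally geodesic surface that survives in all long fillings makes it positive. We do not know whether $d(M)>0$ forces $M$ to contain a closed essential surface, nor whether $d(M)=0$ for every hyperbolic knot in the 3--sphere. It would also be interesting to know whether Theorem~\ref{thm:heegaard} has an analogue for gluing maps given by a random walk on the mapping class group.

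\end{document}
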